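\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\B}{\mathcal B}
\newcommand{\Lc}{\mathcal L}

\title[Strong convergence for free quantum groups]
{Strongly convergent matrix models for free orthogonal and free unitary
quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

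\begin{document}

\begin{abstract}
We prove that, for every sufficiently large $N$, the Hopf $*$-algebras of the
free quantum groups $O_N^+$ and $U_N^+$ have finite dimensional
$*$-representations which converge strongly to the regular representation:
normalized traces converge to the Haar state, and operator norms converge to the
reduced norm. For these $N$ this strengthens both the Connes embedding theorem
of Brannan, Collins and Vergnioux and the residual finiteness theorem of
Chirvasitu. As an application, the reduced C$^*$-algebras $C_r(O_N^+)$ and
$C_r(U_N^+)$ are MF and their extension semigroups are not groups. We also
obtain strongly convergent models for the quantum permutation groups
$S_{N^2}^+$.
\end{abstract}

\keywords{Strong convergence, quantum group, Connes embedding property,
matricial microstates, MF algebra.}

\maketitle

\section{Introduction}

A tracial von Neumann algebra has the Connes embedding property when the moments
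of its generators can be approximated by those of matrices. One can ask for
more, namely that the matrices also reproduce the operator norm of every
polynomial in the generators. This is called \emph{strong convergence}, and it
makes the generated C$^*$-algebra an MF algebra in the sense of \cite{BK}.
Haagerup and Thorbj{\o}rnsen \cite{HT} showed that free groups have strongly
convergent finite dimensional representations. The same is now known for many
other groups; see \cite{MT,GKMP} and the survey \cite{Ma}. The property does not
follow from residual finiteness, since it fails for $SL_4(\Z)$ \cite{MdlS}.

This paper deals with strong convergence for the free orthogonal and free
unitary quantum groups. Brannan, Collins and Vergnioux \cite{BCV} proved that
$L^\infty(O_N^+)$ and $L^\infty(U_N^+)$ are Connes embeddable for $N\ge4$.
Chirvasitu proved that the underlying Hopf $*$-algebras are residually finite
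dimensional, first for $N\neq3$ \cite{Ch15} and then for all $N$ \cite{Ch19},
which also settled Connes embeddability at $N=3$. Analogous results for quantum
permutation and quantum automorphism groups, together with inner faithful matrix
models, appear in \cite{BCF,BEHY}. These approximations control traces, and so
they bound norms only from below. (The strong convergence theorem of \cite{Br}
concerns the limit $N\to\infty$, not matrix models.) To our knowledge, it was
not known for any $N\ge3$ whether $C_r(O_N^+)$ or $C_r(U_N^+)$ is MF.

Our main result, Theorem \ref{thm:main}, supplies the upper bound. There is a
constant $N_0$ such that, for each fixed $N\ge N_0$ and $\G=O_N^+$ or $U_N^+$,
there are unital $*$-homomorphisms $\rho_n:\Pol(\G)\to M_n(\C)$ with
\[
 \lim_{n\to\infty}\tr_n\rho_n(x)=h(x)\quad\text{and}\quad
 \lim_{n\to\infty}\|\rho_n(x)\|=\|x\|_{C_r(\G)}\qquad(x\in\Pol(\G)).
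\]
The first limit alone gives the Connes embedding property and residual finite
dimensionality, and neither of these is used in the proof. The constant $N_0$ is
explicit but very large, and we do not settle the finitely many cases
$3\le N<N_0$.

The models come from the construction in \cite[Theorem 3.6 and Remark 4]{BCV},
which takes convolution powers of the regular representations of two quantum
subgroups. We apply it to two copies of the dual of $\Z_2^{*N}$, the ``free
tori'' studied in \cite{Ch19}, and we show that the convolution powers converge
strongly. The proof is an induction on scales. We introduce numbers $\eta_n$
which measure how well a vector of degree $n$ fixed by the first torus can return
to the fixed subspace. If the $\eta_n$ are small at one scale, then tensors of
much higher degree move a long way in the Cayley trees of the tori. Schur
multipliers on these trees then damp the high degrees and hardly change the low
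ones. This compares the convolution powers with the regular representation, and
shows in turn that the $\eta_n$ are small at the next scale. The damping step
adapts an idea of Guentner and Kaminker \cite{GK}, who showed that Hilbert space
compression above $1/2$ overcomes exponential growth. Our two explicit estimates
use decompositions into creation and annihilation parts, as in the rapid decay
inequalities of Haagerup \cite{Ha} and Vergnioux \cite{Ve}.

Section \ref{sec:prelim} fixes notation. Section \ref{sec:strong} collects facts
on strong convergence and proves the comparison result just described, which is
valid for all $N\ge3$. In Section \ref{sec:main} we carry out the induction and
prove the main theorem. Section \ref{sec:apps} contains applications to
extension semigroups and to quantum automorphism groups.

\section{Preliminaries}\label{sec:prelim}

\subsection{Compact quantum groups}

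We refer to \cite{Wo} for the general theory. Let $\G$ be a compact quantum
group of Kac type, with Hopf $*$-algebra $(\Pol(\G),\Delta)$ and Haar trace $h$.
We write $\lambda$ for the GNS representation of $h$ on $L^2(\G)$, put
$\|x\|_r=\|\lambda(x)\|$, and denote by $C_r(\G)$ the completion of $\Pol(\G)$
in this norm. Tensor products of C$^*$-algebras are minimal, and $\tr_n$ is the
normalized trace on $M_n=M_n(\C)$.

If $\phi:\Pol(\G)\to\B(K)$ is linear and $x\in M_s\otimes\Pol(\G)$, we write
$\phi(x)$ for $(\iota\otimes\phi)(x)$. In particular $\|x\|_r$ is defined for
such $x$. We call $\phi$ \emph{ucp} if it extends to a unital completely
positive map on the enveloping C$^*$-algebra of $\Pol(\G)$. The convolution
$\phi\star\psi=(\phi\otimes\psi)\circ\Delta$ of two linear maps satisfies
\[
 (\phi\star\psi)(v)=\phi(v)_{12}\,\psi(v)_{13}
\]
for every finite dimensional unitary representation $v$ of $\G$. Convolution
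preserves $*$-homomorphisms and ucp maps, and $\phi^{\star0}$ is the counit. If
$\phi,\psi:\Pol(\G)\to\B(K)$ are ucp, then $\phi(v)$ and $\psi(v)$ are
contractions, and therefore
\begin{equation}\label{eq:tele}
 \|\phi^{\star k}(v)-\psi^{\star k}(v)\|\le k\,\|\phi(v)-\psi(v)\|.
\end{equation}
We usually omit tensor factors equal to the identity operator.

\subsection{Free orthogonal and free unitary quantum groups}

Throughout, $N\ge3$ and $H=\C^N$, with standard basis $(e_a)_{a=1}^N$. Following
Wang \cite{Wa}, $\Pol(O_N^+)$ is the universal unital $*$-algebra generated by
the entries of a unitary $N\times N$ matrix $u=[u_{ij}]$ with
$u_{ij}^*=u_{ij}$. For $\Pol(U_N^+)$ one takes instead a matrix $[v_{ij}]$ such
that $[v_{ij}]$ and $[v_{ij}^*]$ are both unitary. In each case the coproduct
makes the generating matrix a representation. By
\cite[Th\'eor\`eme 1]{Ba97}, if $z$ is a Haar unitary which is $*$-free from the
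$u_{ij}$, then $(zu_{ij})$ has the same joint $*$-distribution as $(v_{ij})$.

\subsection{Representation theory of $O_N^+$}

The following facts are due to Banica \cite{Ba96}. Let $H_n\subseteq
H^{\otimes n}$ be the common kernel of the $n-1$ contractions of two adjacent
legs by the bilinear form $\xi\cdot\zeta=\sum_a\xi_a\zeta_a$. The projection
$p_n$ onto $H_n$ commutes with $u^{\otimes n}$. The restrictions $u^n$ of
$u^{\otimes n}$ to $H_n$, $n\ge0$, form a complete list of inequivalent
irreducible representations, and
\[
 u^d\otimes u^m\simeq\bigoplus_{j=0}^{\min(d,m)}u^{d+m-2j}.
\]
Let $\Lc_n$ be the span of the coefficients of $u^n$. The spaces $\Lc_n$ are
mutually orthogonal in $L^2(O_N^+)$, and the elements
$(\dim H_n)^{1/2}u^n_{ij}$ form an orthonormal basis of $\Lc_n$. The space
$\Pol_{\le d}=\bigoplus_{n\le d}\Lc_n$ consists of the polynomials of degree at
most $d$ in the $u_{ij}$.

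\begin{lemma}\label{lem:crude}
For every linear map $\phi:\Pol(O_N^+)\to\B(K)$ and every
$x\in M_s\otimes\Pol_{\le R}$,
\[
 \|\phi(x)\|\le\|x\|_r\sum_{n=0}^R N^n\|\phi(u^n)\|.
\]
\end{lemma}

\begin{proof}
Write $x=\sum_{n,i,j}a^n_{ij}\otimes u^n_{ij}$ and $b^n=\phi(u^n)$. Applying $h$
to $x^*x$ gives $\sum_{i,j}(a^n_{ij})^*a^n_{ij}\le N^n\|x\|_r^2$ for each $n$.
Also $\sum_{i,j}b^n_{ij}(b^n_{ij})^*=(\Tr\otimes\iota)(b^n(b^n)^*)\le
N^n\|b^n\|^2$. By the Cauchy--Schwarz inequality,
$\|\sum_{i,j}(1\otimes b^n_{ij})(a^n_{ij}\otimes1)\|\le N^n\|b^n\|\|x\|_r$. Now
sum over $n$.
\end{proof}

\section{Strong convergence}\label{sec:strong}

\subsection{Strong convergence for tracial $*$-algebras}

Let $A$ be a finitely generated unital $*$-algebra with a tracial state $\tau$
whose GNS representation is bounded. The norm of $x\in A$ in that representation
is
\begin{equation}\label{eq:radius}
 \|x\|_r=\lim_{m\to\infty}\tau\big((x^*x)^m\big)^{1/2m}.
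\end{equation}

\begin{definition}
A sequence of unital $*$-homomorphisms $\rho_n$ from $A$ to C$^*$-algebras $B_n$
with tracial states $\tau_n$ \emph{converges strongly} if
$\tau_n(\rho_n(x))\to\tau(x)$ and $\|\rho_n(x)\|\to\|x\|_r$ for all $x\in A$. If
there is such a sequence in which the $B_n$ are matrix algebras, we say that
$(A,\tau)$ is \emph{purely matricial field} (PMF).
\end{definition}

The name is borrowed from \cite{MdlS}. By \eqref{eq:radius}, convergence of the
traces implies $\liminf_n\|\rho_n(x)\|\ge\|x\|_r$, so only upper bounds on norms
need to be proved. Strongly convergent maps $\rho_n:A\to M_{k_n}$ induce an
embedding of the reduced completion of $A$ into
$\prod M_{k_n}/\bigoplus M_{k_n}$. The existence of such an embedding is the MF
property. Since embeddings are completely isometric, $M_s\otimes A$ is PMF
whenever $A$ is. By \eqref{eq:radius}, any algebra with a trace-preserving
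unital $*$-homomorphism into a PMF algebra is PMF.

Our only input from random matrix theory is the following result of Collins and
Male.

\begin{theorem}[{\cite[Theorem 1.4]{CM}}]\label{thm:CM}
Let $\mathbf Y_n$ be tuples of deterministic $n\times n$ matrices which converge
strongly to a tuple $\mathbf y$ in a C$^*$-algebra with a faithful trace. Let
$\mathbf V_n$ be a $p$-tuple of independent Haar distributed unitaries in $M_n$.
Then almost surely $(\mathbf V_n,\mathbf Y_n)$ converges strongly to
$(\mathbf z,\mathbf y)$, where $\mathbf z$ is a $p$-tuple of free Haar unitaries
which is free from $\mathbf y$.
\end{theorem}

From now on $\Gamma=\Z_2^{*N}$, with generators $g_1,\dots,g_N$ and word length
$|\cdot|$. Group elements are identified with their left translation operators,
and $\tau$ is the canonical trace. Products of copies of $\Gamma$ are known to
have strongly convergent representations (see \cite{MT}). We need them in every
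large dimension, so we recall the standard argument.

\begin{lemma}\label{lem:group}
Let $X\subset\C[\Gamma^k]$ be finite and $\varepsilon>0$. For all large $n$
there is a unitary representation $\gamma$ of $\Gamma^k$ on $\C^n$ with
$|\tr_n\gamma(x)-\tau(x)|<\varepsilon$ and $\|\gamma(x)\|<\|x\|_r+\varepsilon$
for $x\in X$.
\end{lemma}

\begin{proof}
Conjugate the matrix $\operatorname{diag}(1,-1,1,\dots)$ by $N$ independent Haar
unitaries. By Theorem \ref{thm:CM} this yields strongly convergent
representations $\gamma_n$ of $\Gamma$ on $\C^n$, and hence an embedding of
$C_r^*(\Gamma)$ into $\prod M_n/\bigoplus M_n$. Tensoring with an exact
C$^*$-algebra $B$ commutes with this quotient. Thus
$\limsup_n\|(\gamma_n\otimes\iota)(y)\|\le\|y\|$ for every $y$ in the algebraic
tensor product of $\C[\Gamma]\subset C_r^*(\Gamma)$ and $B$. Tensor products of
matrix algebras and copies of $C_r^*(\Gamma)$ are exact \cite{BO}. We may
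therefore replace the $k$ regular representations of $\Gamma$, one at a time, by
representations $\gamma_{n_1},\dots,\gamma_{n_k}$, keeping the required
inequalities. Taking all $n_i$ to be powers of $2$, and then powers of $3$,
gives two solutions of coprime dimensions. Direct sums of copies of these
realize every large dimension.
\end{proof}

\subsection{Convolution powers of two free tori}

Let $w_{ab}=N^{-1/2}\big(\cos\frac{2\pi ab}N+\sin\frac{2\pi ab}N\big)$. The
matrix $[w_{ab}]$ is real orthogonal (it is the discrete Hartley transform), so
the vectors $f_b=\sum_aw_{ab}e_a$ form a second orthonormal basis of $\R^N$. The
formulas
\[
 \pi_e(u)=\sum_{a=1}^Ne_ae_a^*\otimes g_a,\qquad
 \pi_f(u)=\sum_{a=1}^Nf_af_a^*\otimes g_a
\]
define unitaries with self-adjoint entries, and hence $*$-homomorphisms
$\pi_e,\pi_f:\Pol(O_N^+)\to\C[\Gamma]$. They realize the dual of $\Gamma$ as a
quantum subgroup of $O_N^+$ in two ways. Put $K=\ell^2(\Gamma^2)$ and
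\[
 \sigma_k=(\pi_e\star\pi_f)^{\star k}:\Pol(O_N^+)\to\C[\Gamma^{2k}]
 \subset\B(K^{\otimes k}).
\]
When $t\le k$, we let $\sigma_t$ act on the first $t$ legs of $K^{\otimes k}$.

A word $a_1\cdots a_n$ in the letters $1,\dots,N$ \emph{represents}
$g_{a_1}\cdots g_{a_n}$, and it is \emph{trivial} if it represents $1$. We have
$\pi_e(u^{\otimes n})=\sum_{|g|\le n}Q_n(g)\otimes g$, where $Q_n(g)$ projects
onto the span of the vectors $e_{a_1}\otimes\dots\otimes e_{a_n}$ whose words
represent $g$. Since $p_n$ commutes with $u^{\otimes n}$, it commutes with every
$Q_n(g)$. Let $P_n$ be the restriction of $Q_n(1)$ to $H_n$, and define
\[
 z_n=P_nu^nP_n\in\B(H_n)\otimes\Lc_n,\qquad
 \eta_n=\limsup_{k\to\infty}\|\sigma_k(z_n)\|.
\]
We first show that if the $\eta_n$ are small on one range of degrees, then words
of much larger degree are long on average. Subwords always consist of
consecutive letters.

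\begin{lemma}\label{lem:words}
Let $D,L\ge1$ be integers. If a word of length $n\ge2DL$ has no trivial subword
with length in $(D,2D]$, then it represents an element $g$ with $|g|\ge L$.
\end{lemma}

\begin{proof}
Trivial words have even length. A trivial word of length $>2D$ is either a
concatenation of two nonempty trivial words, or has the form $aya$ with $a$ a
letter and $y$ trivial. In both cases it has a shorter trivial subword of length
$>D$. By descent, our word has no trivial subword of length $>D$. It is obtained
from the reduced word of $g$ by inserting a trivial word, possibly empty, in
each of the $|g|+1$ gaps. Hence $n\le|g|+(|g|+1)D$, which is less than $2DL$ if
$|g|<L$.
\end{proof}

\begin{lemma}\label{lem:average}
Let $D,L,R\ge1$ be integers with $R\sum_{D<d\le2D}\eta_d<1/4$. Let $F_n$ be the
restriction of $\sum_{|g|\ge L}Q_n(g)$ to $H_n$. Then for all large $k$,
\[
 \frac1k\sum_{t=0}^{k-1}\sigma_t(u^n)\,F_n\,\sigma_t(u^n)^*\ge\frac34
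 \qquad(2DL\le n\le R).
\]
\end{lemma}

\begin{proof}
For $X\in\B(H^{\otimes n})$ put
$A_k(X)=\frac1k\sum_{t<k}\sigma_t(u^{\otimes n})X\sigma_t(u^{\otimes n})^*$.
The projections $E_t=\sigma_t(u^d)P_d\,\sigma_t(u^d)^*$ satisfy
$\|E_sE_t\|=\|\sigma_{|t-s|}(z_d)\|$. Since
$\|\sum_tE_t\|=\|[E_sE_t]_{s,t}\|\le\max_s\sum_t\|E_sE_t\|$, we get
\begin{equation}\label{eq:fraction}
 \limsup_{k\to\infty}\|A_k(Q_d(1))\,p_d\|\le\eta_d.
\end{equation}

Next let $I\subseteq\{1,\dots,n\}$ be an interval of length $d$, and let $Q_I$
be $Q_d(1)$ acting on the legs in $I$. Factor
$\sigma_t(u^{\otimes n})=X_tY_tZ_t$ according to the legs before $I$, in $I$,
and after $I$. The unitary $Z_t$ commutes with $Q_I$. The unitary $X_t^*X_k$
acts only on the legs before $I$ and on the last $k-t$ copies of $K$, so it
commutes with $Y_tQ_IY_t^*$. It follows that
\[
 A_k(Q_I)=X_k\Big(\frac1k\sum_{t<k}Y_tQ_IY_t^*\Big)X_k^*.
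\]
The copy of $p_d$ on the legs in $I$ dominates $p_n$ and commutes with $X_k$.
Therefore $\|A_k(Q_I)p_n\|\le\|A_k(Q_d(1))p_d\|$.

For $n\ge2DL$, Lemma \ref{lem:words} gives
$\sum_{|g|<L}Q_n(g)\le\sum_IQ_I$, where $I$ runs over the intervals with length
in $(D,2D]$. If $n\le R$ there are at most $R$ intervals of each length. Apply
$A_k$, restrict to $H_n$, and use \eqref{eq:fraction}.
\end{proof}

\subsection{Schur multipliers and a comparison with the reduced norm}

We now perturb $\sigma_k$ so that long words are damped. The essential point is
that damping at distance of order $l$ changes the low degrees by $O(l^{-2})$,
and not just by $O(l^{-1})$.

\begin{proposition}\label{prop:damp}
Let $D,l,R\ge1$ be integers with $R\sum_{D<d\le2D}\eta_d<1/4$. There are $k\ge1$
and a ucp map $\phi:\Pol(O_N^+)\to\B(K^{\otimes k})$ such that
\[
 \|\phi(u^n)-\sigma_k(u^n)\|\le\frac{n^2}{l^2}\quad(n\ge0),\qquad
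 \|\phi(u^n)\|\le\frac45\quad(8Dl\le n\le R).
\]
\end{proposition}

\begin{proof}
View $\Gamma$ as a tree with edges $\{x,g_ax\}$, so that $x$ and $gx$ are at
distance $|g|$. Fix an end, and let $x=x(0),x(1),\dots$ be the ray from $x$ to
it. Define unit vectors
\[
 \zeta_x=c^{-1/2}\sum_{j=0}^{2l}\min(j,2l-j)\,\delta_{x(j)}\in\ell^2(\Gamma),
 \qquad c=\frac{2l^3+l}3.
\]
Every edge has the form $\{x,x(1)\}$, and
$\|\zeta_x-\zeta_{x(1)}\|^2=2l/c\le3/l^2$. Hence
\[
 1-\langle\zeta_{gx},\zeta_x\rangle=\frac12\|\zeta_{gx}-\zeta_x\|^2
 \le\frac{3|g|^2}{2l^2}.
\]
These inner products lie in $[0,1]$, and they vanish when $|g|\ge4l$. Let $M$ be
the Schur multiplier on $\B(\ell^2(\Gamma))$ with kernel
$\langle\zeta_x,\zeta_y\rangle$. It is unital and completely positive, and
$M(g)=m_gg$ with $m_g$ a diagonal operator. The operator
$G_n=\sum_gQ_n(g)|_{H_n}\otimes(1-m_g)$ satisfies
\[
 F_n\le G_n\le1,\qquad\|G_n\|\le\frac{3n^2}{2l^2},
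\]
where $F_n$ is as in Lemma \ref{lem:average} with $L=4l$.

Take $k$ from that lemma, put $s=1/(2k)$, and set
\[
 \phi_0=\big((1-s)\pi_e+s\,M\circ\pi_e\big)\star\pi_f,\qquad
 \phi=\phi_0^{\star k}.
\]
Then $\phi_0(u^n)=(1-sG_n)\sigma_1(u^n)$, so the first estimate follows from
\eqref{eq:tele}. Let $G_n^{(t)}$ be the copy of $G_n$ which acts on $H_n$ and
the $t$-th leg of $K^{\otimes k}$. Moving the unitaries to the right gives
\[
 \phi(u^n)=(1-sB_0)\cdots(1-sB_{k-1})\,\sigma_k(u^n),\qquad
 B_t=\sigma_t(u^n)\,G_n^{(t+1)}\sigma_t(u^n)^*.
\]
Here $0\le B_t\le1$. For $8Dl\le n\le R$, Lemma \ref{lem:average} gives
$3/8\le s\sum_tB_t\le1/2$. Expanding the product, we obtain
\[
 \|\phi(u^n)\|\le\Big\|1-s\sum_tB_t\Big\|+(1+s)^k-1-sk
 \le\frac58+e^{1/2}-\frac32<\frac45.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:compare}
Let $d,D,J\ge1$ be integers and $0<\varepsilon\le1$. Assume that
\begin{equation}\label{eq:hyp}
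 \sum_{D<n\le2D}\eta_n<\frac{\varepsilon}{1600\,J^2D^2d^4\log N}.
\end{equation}
Then there are $k\ge1$ and a ucp map $\psi:\Pol(O_N^+)\to\B(K^{\otimes k})$ with
the following properties.
\begin{enumerate}
\item $\|\psi(u^n)-\sigma_k(u^n)\|\le\varepsilon$ for all $n\le d$.
\item $\|(\alpha\star\psi\star\beta)(x)\|\le N^{1/J}\|x\|_r$ for all ucp maps
$\alpha,\beta$, all $s\ge1$ and all $x\in M_s\otimes\Pol_{\le d}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put
\[
 l=\lceil48JDd^3\varepsilon^{-1}\log N\rceil,\qquad m=4JDl,\qquad R=2md,
 \qquad T=\lceil5R\log N\rceil.
\]
Then $R\le400J^2D^2d^4\varepsilon^{-1}\log N$, so Proposition \ref{prop:damp}
provides $k_0$ and $\phi$. Let $\psi=\phi^{\star T}$ and $k=Tk_0$. By
\eqref{eq:tele}, for $n\le d$ we have
\[
 \|\psi(u^n)-\sigma_k(u^n)\|\le\frac{6Rd^2\log N}{l^2}
 =\frac{48JDd^3\log N}{l}\le\varepsilon.
\]
Now let $\theta=\alpha\star\psi\star\beta$. We have $\|\theta(u^n)\|\le1$ for
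all $n$, and $\|\theta(u^n)\|\le(4/5)^T\le N^{-R}$ for $8Dl\le n\le R$. Thus
\[
 \sum_{n\le R}N^n\|\theta(u^n)\|\le\sum_{n<8Dl}N^n+2\le N^{8Dl}=N^{2m/J}.
\]
The element $(x^*x)^m$ belongs to $M_s\otimes\Pol_{\le R}$. The Schwarz
inequality for $\theta$, Jensen's inequality for states, and Lemma
\ref{lem:crude} give in turn
\[
 \|\theta(x)\|^{2m}\le\|\theta(x^*x)\|^m\le\|\theta((x^*x)^m)\|
 \le N^{2m/J}\|x\|_r^{2m}.\qedhere
\]
\end{proof}

\section{Strong convergence for $O_N^+$ and $U_N^+$}\label{sec:main}

The following two theorems hold with an absolute constant $N_0$.

\begin{theorem}\label{thm:tori}
For $N\ge N_0$, the $*$-homomorphisms
$\sigma_k:(\Pol(O_N^+),h)\to(C_r^*(\Gamma^{2k}),\tau)$ converge strongly as
$k\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $N\ge N_0$, and let $\G$ be $O_N^+$ or $U_N^+$. There are unital
$*$-homomorphisms $\rho_n:\Pol(\G)\to M_n$, $n\ge1$, such that
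\[
 \tr_n\rho_n(x)\to h(x)\quad\text{and}\quad\|\rho_n(x)\|\to\|x\|_r
 \qquad(x\in\Pol(\G)).
\]
In particular, $(\Pol(\G),h)$ is PMF and $C_r(\G)$ is an MF algebra.
\end{theorem}

We first deduce the second theorem from the first.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X\subset\Pol(O_N^+)$ be finite and $\varepsilon>0$. By Theorem
\ref{thm:tori}, some $\sigma_k$ preserves traces and norms on $X$ up to
$\varepsilon$. Apply Lemma \ref{lem:group} to
$\sigma_k(X)\subset\C[\Gamma^{2k}]$. For all large $n$ we obtain a
representation $\rho=\gamma\circ\sigma_k$ on $\C^n$ with
$|\tr_n\rho(x)-h(x)|<2\varepsilon$ and $\|\rho(x)\|<\|x\|_r+2\varepsilon$ for
$x\in X$. Let $X$ exhaust the polynomials with coefficients in $\mathbb Q[i]$,
and let $\varepsilon\to0$. A diagonal argument gives the sequence $(\rho_n)$,
where we use multiples of the counit for the finitely many initial values of
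$n$. Convergence extends to all polynomials because $\|\rho_n(u_{ij})\|\le1$.

For $U_N^+$, let $V_n\in M_n$ be a Haar distributed unitary. The matrices
$[V_n\rho_n(u_{ij})]$ and $[\rho_n(u_{ij})V_n^*]$ are unitary, so
$v_{ij}\mapsto V_n\rho_n(u_{ij})$ defines a representation of $\Pol(U_N^+)$. By
Theorem \ref{thm:CM}, these tuples almost surely converge strongly to
$(zu_{ij})$, with $z$ a Haar unitary free from the $u_{ij}$. This limit has the
$*$-distribution of $(v_{ij})$, and by \eqref{eq:radius} it has the same norms.
\end{proof}

\begin{remark}
The proof below works with $N_0=10^{120}$, a value we have not tried to
optimize. We expect Theorem \ref{thm:main} to hold for all $N\ge3$. The main
obstacle is to start the induction: Lemma \ref{lem:base} verifies \eqref{eq:hyp}
at $D=1$ only when $N$ is large.
\end{remark}

\subsection{Proof of Theorem \ref{thm:tori}}

By Theorem \ref{thm:compare}, the task is to show that $\eta_n$ decays quickly.
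We begin with the corresponding statement in the regular representation.

\begin{lemma}\label{lem:regular}
For $N\ge36$ and $d\ge1$ we have $\|z_d\|_r\le(d+1)(6/\sqrt N)^{d/4}$.
\end{lemma}

\begin{proof}
By the fusion rules, $\lambda(z_d)=\sum_{j=0}^dZ_j$, where $Z_j$ maps
$H_d\otimes\Lc_m$ into $H_d\otimes\Lc_{d+m-2j}$ for $m\ge j$ and vanishes on it
for $m<j$. It suffices to prove that
\begin{equation}\label{eq:Z}
 \|Z_j\|=\|Z_{d-j}\|\qquad\text{and}\qquad\|Z_j\|^2\le(6/\sqrt N)^j,
\end{equation}
since one of $j$ and $d-j$ is at least $d/2$.

The $*$-automorphism $\kappa:u_{ij}\mapsto u_{ji}$ reverses the coproduct, so it
preserves $h$. It also preserves each $\Pol_{\le m}$, and hence each $\Lc_m$.
The unitary $\Sigma$ which reverses the order of the legs of $H^{\otimes d}$
commutes with $p_d$ and $Q_d(1)$, and
$(u^{\otimes d})^*=\Sigma\,\kappa(u^{\otimes d})\,\Sigma$. So $\lambda(z_d)^*$
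is conjugate to $\lambda(z_d)$ by a unitary which preserves every
$H_d\otimes\Lc_m$. This proves the equality in \eqref{eq:Z}.

Fix $m\ge j$, put $m'=d+m-2j$, and let $V:H_{m'}\to H_d\otimes H_m$ be an
isometric intertwiner. Write $u^m_{\xi,\zeta}$ for the coefficient
$(\xi^*\otimes1)u^m(\zeta\otimes1)$, and identify $H_m\otimes\overline{H_m}$
unitarily with $\Lc_m$ by
$\zeta\otimes\bar\xi\mapsto(\dim H_m)^{1/2}u^m_{\xi,\zeta}$. If $(\omega_i)$ is
an orthonormal basis of $H_d$ and $\omega\in H_d$, then
\[
 \lambda(u^d)(\omega\otimes u^m_{\xi,\zeta})
 =\sum_i\omega_i\otimes(u^d\otimes u^m)_{\omega_i\otimes\xi,\,\omega\otimes\zeta}.
\]
Thus $\lambda(u^d)$ maps the summand $V(H_{m'})\otimes\overline{H_m}$ of
$H_d\otimes\Lc_m$ into $H_d\otimes\Lc_{m'}$, and likewise for the other
irreducible summands of $H_d\otimes H_m$. The restriction of $Z_j$ to
$H_d\otimes\Lc_m$ therefore has norm at most $\|(P_d\otimes1)V\|$.

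To estimate this norm, consider the invariant vector
$t_j=\sum e_{a_1}\otimes\dots\otimes e_{a_j}\otimes e_{a_j}\otimes\dots\otimes
e_{a_1}$, and put $S=1^{\otimes(d-j)}\otimes t_j\otimes1^{\otimes(m-j)}$. By
multiplicity one, $(p_d\otimes p_m)S|_{H_{m'}}=cV$ for a scalar $c$. Let
$r=\lfloor N/2\rfloor-1\ge N/3$ and $y_s=(e_{2s+1}+ie_{2s+2})/\sqrt2$ for
$0\le s\le r$. We have $y_s\cdot y_{s'}=0$ for all $s,s'$, and
$\bar y_s\cdot y_0=0$ for $s\ge1$. Hence $y_0^{\otimes m'}\in H_{m'}$, and the
$r^j$ orthonormal vectors
\[
 y_0^{\otimes(d-j)}\otimes y_{s_1}\otimes\dots\otimes y_{s_j}\otimes
 \bar y_{s_j}\otimes\dots\otimes\bar y_{s_1}\otimes y_0^{\otimes(m-j)}
 \qquad(1\le s_1,\dots,s_j\le r)
\]
lie in $H_d\otimes H_m$. Each has inner product $1$ with $Sy_0^{\otimes m'}$, so
$|c|^2\ge(N/3)^j$.

On the other hand, $S^*(Q_d(1)\otimes1)S$ is diagonal in the standard basis.
Each diagonal entry counts the words of length $j$ which represent some given
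element of $\Gamma$. This number is at most $\|\sum_ag_a\|^j$, and
$\|\sum_ag_a\|=2\sqrt{N-1}$ is the spectral radius of the $N$-regular tree. As
$Q_d(1)$ commutes with $p_d$, we conclude that
\[
 \|(P_d\otimes1)V\|^2\le|c|^{-2}\|(Q_d(1)\otimes1)S\|^2
 \le(3/N)^j(2\sqrt N)^j=(6/\sqrt N)^j.
\]
Taking the supremum over $m$ proves the inequality in \eqref{eq:Z}.
\end{proof}

The next lemma starts the induction. It is the only place where the choice of
the basis $(f_a)$ matters.

\begin{lemma}\label{lem:base}
We have $\eta_1=0$ and $\eta_2\le12/\sqrt N$.
\end{lemma}

\begin{proof}
The first claim holds because $P_1=0$. For the second, put $\mu=\sqrt{2/N}$, so
that $|w_{ab}|\le\mu$. Write $g_a=c_a+c_a^*$, where $c_a\delta_x=\delta_{g_ax}$
if $|g_ax|>|x|$, and $c_a\delta_x=0$ otherwise. The $c_a$ are partial isometries
with mutually orthogonal ranges, and $c_a^*c_a+c_ac_a^*=1$.

Fix $k\ge2$. For $1\le t\le2k$, let $b^t_a=e_a$ if $t$ is odd and $b_a^t=f_a$ if
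$t$ is even. Put $C_t=\sum_ab_a^t(b_a^t)^*\otimes c_a$, with $c_a$ acting on the
$t$-th copy of $\ell^2(\Gamma)$, and $U_t=C_t+C_t^*$. The $C_t$ are contractions
and $\sigma_k(u)=U_1U_2U_3U_4W$, where $W=U_5\cdots U_{2k}$ is a unitary with
self-adjoint entries. On $H\otimes H\otimes K^{\otimes k}$ we write $X'$ and
$X''$ for the copies of an operator $X$ which use the first and the second leg
$H$, respectively. Then
\begin{equation}\label{eq:two}
 \sigma_k(u^{\otimes2})=U_1'U_2'U_3'U_4'\;U_1''U_2''U_3''U_4''\;W'W''.
\end{equation}
Let $Q_e=\sum_ae_ae_a^*\otimes e_ae_a^*$, and define $Q_f$ similarly. We regard
$P_2=Q_ep_2$ as an operator on $H\otimes H$. We claim that
\begin{align}
 &\|C_t^*C_{t+1}\|\le\mu,\label{eq:a}\\
 &\|Q_eC_1'C_2'\|\le\mu,\qquad
  \|(C_3'')^*(C_4'')^*W'W''Q_e\|\le\mu,\label{eq:b}\\
 &\|(C_2')^*C_2''\,(C_3')^*C_3''\,p_2\|\le2\mu.\label{eq:c}
\end{align}

For $X=C_t^*C_{t+1}$, orthogonality of the ranges of the $c_a$ gives
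\[
 X^*X=\sum_{a,a'}w_{aa'}^2\,b_{a'}^{t+1}(b_{a'}^{t+1})^*\otimes
 c_ac_a^*\otimes c_{a'}^*c_{a'}\le\mu^2,
\]
which is \eqref{eq:a}.

For the second inequality in \eqref{eq:b}, let $Y=C_4''C_3''$ and
$Z=W'W''Q_e(W'W'')^*$. The operator $Z$ does not act on the third and fourth
copies of $\ell^2(\Gamma)$. Let $Z_a\ge0$ be its compression by the vector $f_a$
in the second leg $H$. Up to the order of the legs,
\[
 Y^*ZY=\sum_{a,a'}w_{aa'}^2\,Z_a\otimes e_{a'}e_{a'}^*\otimes
 c_{a'}^*c_{a'}\otimes c_a^*c_a\le\mu^2\Big\|\sum_aZ_a\Big\|.
\]
Now $\sum_aZ_a$ is the partial trace of $Z$ over the second leg $H$. It equals
\[
 W'\Big(\sum_ae_ae_a^*\otimes\sum_iW_{ia}W_{ia}^*\Big)(W')^*=1,
\]
because $W$ is unitary and $W_{ia}^*=W_{ia}$. The first inequality in
\eqref{eq:b} is the same computation on the first leg $H$, with $Y=C_1'C_2'$ and
$Z=Q_e$.

For \eqref{eq:c}, let $E=1-p_2$ be the projection onto the line spanned by
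$\sum_ae_a\otimes e_a=\sum_af_a\otimes f_a$. The operator $Q_fQ_e-E$ has the
same norm as the matrix with entries
$w_{ab}^2-\frac1N=\frac1N\sin\frac{4\pi ab}N$. The rows of $[e^{4\pi iab/N}]$
are rows of the Fourier matrix, each repeated at most twice, so this matrix has
norm at most $\sqrt{2N}$. Hence $\|Q_fQ_e-E\|\le\mu$. Moreover
$(C_2')^*C_2''=(C_2')^*C_2''Q_f$, and
\[
 (C_3')^*C_3''=Q_e-\Pi,\qquad
 \Pi=\sum_ae_ae_a^*\otimes e_ae_a^*\otimes c_ac_a^*\le Q_e.
\]
Here $\Pi$ is a projection, $\|E\Pi E\|=\frac1N\|\sum_ac_ac_a^*\|\le\frac1N$,
and $EQ_ep_2=0$. So the left side of \eqref{eq:c} is at most
$\|Q_fQ_e-E\|+\|E\Pi\|\le2\mu$.

Now compress \eqref{eq:two} by $P_2$ and make four substitutions in turn.
Replacing $U_2'$ by $(C_2')^*$ produces an error of at most
$\|Q_eU_1'C_2'\|\le2\mu$, by \eqref{eq:a} and \eqref{eq:b}. Replacing then
$U_3'$ by $(C_3')^*$ costs at most $\mu$, by \eqref{eq:a}. In the same way,
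replacing $U_3''$ by $C_3''$ costs at most
$\|(C_3'')^*U_4''W'W''Q_e\|\le2\mu$, and replacing then $U_2''$ by $C_2''$ costs
at most $\mu$. After commuting operators which act on disjoint legs, we are left
with
\[
 P_2\,U_1'U_1''\;(C_2')^*C_2''\,(C_3')^*C_3''\;U_4'U_4''W'W''\,P_2.
\]
Since $U_4'U_4''W'W''$ commutes with $p_2$, this has norm at most $2\mu$ by
\eqref{eq:c}. Altogether $\|\sigma_k(z_2)\|\le8\mu\le12/\sqrt N$.
\end{proof}

In the induction step we use a further convolution power to turn the error
$\varepsilon$ of Theorem \ref{thm:compare} into an exponentially small one.

\begin{proposition}\label{prop:decay}
If $N\ge N_0=10^{120}$, then $\eta_d\le2N^{-d/10}$ for all $d\ge1$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:base} covers $d=1,2$. Let $d\ge3$, and assume the claim in all
smaller degrees. Put $D=\lfloor(d-1)/2\rfloor$, $J=20$ and
$\varepsilon=N^{-1/10}$. Then $2D<d\le2D+2$, and
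$\sum_{D<n\le2D}\eta_n\le4\varepsilon^{D+1}$. So \eqref{eq:hyp} follows from
\[
 N^{D/10}>6400\cdot20^2\,D^2(2D+2)^4\log N.
\]
For $D=1$ this holds because $N^{1/10}/\log N>10^9$. When $D$ increases by one,
the left side is multiplied by at least $10^{12}$ and the right side by at most
$2^6$. Hence it holds for all $D$.

Take $k$ and $\psi$ from Theorem \ref{thm:compare}, and let $\nu=\sigma_k-\psi$.
For $k'\ge dk$, substituting $\sigma_k=\nu+\psi$ repeatedly gives
\[
 \sigma_{k'}=\nu^{\star d}\star\sigma_{k'-dk}
 +\sum_{t=0}^{d-1}\nu^{\star t}\star\psi\star\sigma_{k'-(t+1)k}.
\]
Evaluate this at $z_d=P_du^dP_d$. The first term has norm at most
$\|\nu(u^d)\|^d\le\varepsilon^d$. Each $\nu^{\star t}$ is a signed sum of $2^t$
ucp maps, so Theorem \ref{thm:compare}(2) bounds the remaining terms by
$2^dN^{1/20}\|z_d\|_r$ in total. By Lemma \ref{lem:regular} and the inequalities
$d+1\le2^d$, $4\cdot6^{1/4}<7$ and $d\ge3$, we get
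\[
 \eta_d\le N^{-d/10}+\big(7N^{1/60-1/8}\big)^d\le2N^{-d/10},
\]
where the last step uses $7\le N^{1/120}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
We begin with the traces. Let $\tilde P_n$ be the analogue of $P_n$ for the
basis $(f_a)$. As in \cite[Proposition 3.5]{BCV},
$(\tau\circ\sigma_k)(u^n)=(P_n\tilde P_n)^k$ converges to the projection
$P_n\wedge\tilde P_n$. If this projection were nonzero for some $n\ge1$, we
would have $\|\sigma_k(z_n)\|\ge\|P_n(P_n\tilde P_n)^kP_n\|=1$ for all $k$,
contradicting Proposition \ref{prop:decay}. Hence $\tau\circ\sigma_k\to h$
pointwise.

Now fix $d\ge1$, $x\in\Pol_{\le d}$, $J\ge1$ and $0<\varepsilon\le1$. By
Proposition \ref{prop:decay}, condition \eqref{eq:hyp} holds once $D$ is large
enough. Take $k$ and $\psi$ from Theorem \ref{thm:compare}. For $k'\ge k$ we
have
\[
 \sigma_{k'}=\psi\star\sigma_{k'-k}+(\sigma_k-\psi)\star\sigma_{k'-k}.
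\]
Apply Theorem \ref{thm:compare}(2) to the first term and Lemma \ref{lem:crude}
to the second. This gives
\[
 \limsup_{k'\to\infty}\|\sigma_{k'}(x)\|
 \le\Big(N^{1/J}+\varepsilon\sum_{n\le d}N^n\Big)\|x\|_r.
\]
Letting $J\to\infty$ and $\varepsilon\to0$ proves the upper bound. The lower
bound follows from the convergence of the traces.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Extension semigroups}

Strong convergence for free groups was proved in \cite{HT} in order to show that
the Brown--Douglas--Fillmore semigroup $\Ext(C_r^*(F_2))$ is not a group. The
underlying principle goes back to Voiculescu: if a separable unital MF algebra
$A$ is not quasidiagonal, then $\Ext(A)$ is not a group (see
\cite[Lemma 4.2.1]{HLSW}).

\begin{corollary}
For $N\ge N_0$, neither $\Ext(C_r(O_N^+))$ nor $\Ext(C_r(U_N^+))$ is a group.
\end{corollary}

\begin{proof}
Let $A$ be either algebra, and let $[x_{ij}]$ be its fundamental matrix. By
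Theorem \ref{thm:main} it suffices to check that $A$ is not quasidiagonal. If it
were, there would be asymptotically multiplicative ucp maps $\phi_n$ from $A$ to
matrix algebras \cite[Chapter 7]{BO}. This would give
\[
 \Big\|\sum_{i,j}x_{ij}\otimes\overline{x_{ij}}\Big\|_{A\otimes\overline A}
 \ge\sum_{i,j}\tr\big(\phi_n(x_{ij})\phi_n(x_{ij})^*\big)\longrightarrow N.
\]
The antipode composed with the adjoint induces an isomorphism $\overline A\to A$
which sends $\overline{x_{ij}}$ to $x_{ji}$. So the left side equals
$\|\Delta(\chi)\|=\|\chi\|_r$, where $\chi=\sum_ix_{ii}$. The character $\chi$
is a standard semicircular or circular element \cite{Ba96,Ba97}, so
$\|\chi\|_r=2<N$, a contradiction.
\end{proof}

\subsection{Quantum automorphism groups}

For a finite dimensional C$^*$-algebra $B$, let $\Aut^+(B)$ be its quantum
automorphism group with respect to the Plancherel trace. In particular
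$\Aut^+(\C^m)=S_m^+$.

\begin{corollary}
If $\dim B=N^2$ with $N\ge N_0$, then $(\Pol(\Aut^+(B)),h)$ is PMF. In
particular, $C_r(S_{N^2}^+)$ is an MF algebra.
\end{corollary}

\begin{proof}
By \cite{Ba99}, $\Pol(\Aut^+(M_N))$ is a Hopf $*$-subalgebra of $\Pol(O_N^+)$,
so it is PMF. By \cite[Theorem A]{BEHY}, for every $B$ of dimension $N^2$ there
are a finite abelian group $\Lambda$, an integer $s$, and trace-preserving
actions such that
\[
 \Pol(\Aut^+(B))\rtimes\Lambda\rtimes\Lambda\cong M_s\otimes\Pol(S_{N^2}^+)
\]
as tracial $*$-algebras. The regular representation embeds a crossed product
$A\rtimes\Lambda$ into $M_{|\Lambda|}\otimes A$ and preserves the trace. The PMF
property passes to matrix amplifications and to subalgebras. Taking $B=M_N$
therefore shows that $\Pol(S_{N^2}^+)$ is PMF, and the displayed isomorphism
then gives the result for every $B$.
\end{proof}

\end{document}
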